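\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\pr}{\partial_r}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cA}{\mathcal A}

\title[Price's law for Einstein--Yang--Mills black holes]{Price's law and final states for spherically symmetric Einstein--Yang--Mills black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study purely magnetic $SU(2)$ Einstein--Yang--Mills black holes in spherical symmetry. For any coupling and localized data of any size, we show that a solution which approaches Schwarzschild locally, with no rate assumed, obeys a Price's law. The Yang--Mills potential tends to its vacuum value like $v^{-4}$ on the horizon and at finite radius, and like $u^{-2}$ at null infinity. The coefficient is a multiple of the final value of the Newman--Penrose constant, and it is nonzero for generic small data. If gravity is weak relative to the data, which may be arbitrarily large, we prove that the solution converges to a single static black hole. This covers all localized Yang--Mills fields of this type on a fixed Schwarzschild background, and it gives the asymptotic stability of Schwarzschild in this class for every coupling.
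\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the late-time behaviour of solutions to the Einstein--Yang--Mills (EYM) equations
\begin{equation}\label{EYM}
\mathrm{Ric}(g)-\tfrac12R(g)g=8\pi G\,\mathbf T[F],\qquad \mathbf D^\mu F_{\mu\nu}=0,
\end{equation}
with gauge group $SU(2)$, outside a spherically symmetric black hole.

\subsection{Foliation and reduced equations}
We foliate spacetime by ingoing null cones $\{v=\mathrm{const}\}$ and take a purely magnetic connection:
\[
g=-\kappa^2N\,dv^2+2\kappa\,dv\,dr+r^2g_{\mathbb S^2},\qquad
A=WT_1\,d\theta+(WT_2+\cot\theta\,T_3)\sin\theta\,d\varphi .
\]
Here $T_1,T_2,T_3$ is the standard basis of $\mathfrak{su}(2)$, $N=1-2m/r$, and $\kappa>0$, $m$, $W$ are functions of $(v,r)$. Set
\[
\lambda=\tfrac12\kappa N,\quad D=\partial_v+\lambda\pr,\quad Z=\pr W,\quad X=DW,\quad P=(1-W^2)^2,\quad P'=4W(W^2-1).
\]
The integral curves of $D$ are the \emph{outgoing rays}. Equations \eqref{EYM} become
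\begin{subequations}\label{sys}
\begin{align}
\pr\kappa&=\frac{2\alpha\kappa Z^2}{r},\label{E1}\\
\pr m&=\alpha\Big(NZ^2+\frac{P}{2r^2}\Big),\label{E2}\\
\pr X&=\frac{\kappa P'}{8r^2},\label{E3}\\
Dm&=\alpha\Big(\frac{2X^2}{\kappa}+\frac{\lambda P}{2r^2}\Big),\label{E4}
\end{align}
\end{subequations}
where $\alpha\ge0$ is a constant multiple of $G$. For $\alpha=0$ this is the Yang--Mills equation on a fixed Schwarzschild background. The \emph{energy} outside a sphere is
\[
e(v,r)=\int_r^\infty\Big(NZ^2+\frac{P}{2\rho^2}\Big)d\rho .
\]
A \emph{static black hole} is a $v$-independent solution of finite energy on some $[r_+,\infty)$, with $N(r_+)=0$ and $N>0$ for $r>r_+$. Examples are Schwarzschild ($W\equiv\pm1$), magnetic Reissner--Nordstr\"om ($W\equiv0$) and the coloured black holes \cite{Biz,SWY}.

\subsection{Localized solutions}
We scale the initial Bondi mass to $1$.

\begin{definition}
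A smooth solution on $v\ge0$ is \emph{localized} if $W=m=\kappa=1$ outside the outgoing ray through some point $(0,R_0)$. It has a \emph{black hole exterior} if it is defined on $\{v\ge0,\ r\ge r_H(v)\}$, where $r=r_H(v)>0$ is a bounded outgoing ray, and $N>0$ for $r>r_H(v)$. The horizon radius $r_H$ is then nondecreasing, and we denote its limit by $r_+$.
\end{definition}

A localized solution is determined by $W_{\rm in}=W(0,\cdot)$. Fix a large $R\ge R_0$. Let $u=v$ for $r\le R$, and extend $u$ to $r\ge R$ as a constant along outgoing rays. When $W=W_0(u)+W_1(u)r^{-1}+o(r^{-1})$ along these rays, we call $W_0$ and $W_1$ the \emph{radiation fields}. The Bondi time $u_B$ is the reparametrization of $u$ for which $g_{u_Br}\to-1$ as $r\to\infty$.

\subsection{Two conditions}

\begin{definition}[\textbf{Weak gravity condition}]
Let $W_{\rm in}\in C^\infty([1,\infty))$ be equal to $1$ for $r\ge R_0$, and put $K=\|W_{\rm in}-1\|_{C^1}$. The condition with parameters $(K_0,\varepsilon_0)$ is that $K\le K_0$ and $\alpha K^2\le\varepsilon_0$.
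\end{definition}

\begin{definition}[\textbf{Settling condition}]
A localized solution with a black hole exterior satisfies this condition if there is $\sigma\in\{\pm1\}$ such that, for every $R$,
\[
\lim_{v\to\infty}\ \sup_{r_H(v)\le r\le R}\big(|W-\sigma|+|Z|\big)=0 .
\]
\end{definition}

The second condition involves no smallness, no rate, and no uniformity near null infinity.

\subsection{Main theorems}

\begin{thm}[\textbf{Weak gravity condition implies a static final state}]\label{thm:A}
For all $K_0$ and $R_0$ there are $\varepsilon_0,K_1>0$ such that the following holds under the weak gravity condition. The localized solution with data $W_{\rm in}$ has a black hole exterior. As $v\to\infty$, $(W,Z,\kappa,m)$ converges to a static black hole, uniformly on compact subsets of $[r_+,\infty)$. If the limit is Schwarzschild, the settling condition holds. This is always the case when $K\le K_1$.
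\end{thm}

\begin{remark}
For $\alpha=0$ the theorem applies to every $W_{\rm in}$. For data of any given size it applies to all small $\alpha$, or equivalently, by scaling, to all large black holes. For any given $\alpha$ it applies to all small data.
\end{remark}

\begin{thm}[\textbf{Settling condition implies Price's law}]\label{thm:B}
Let $\alpha\ge0$ be arbitrary and assume the settling condition. Then the radiation fields exist, the integral
\[
I=\int(W_0^2-1)\,W_1\,du_B
\]
converges absolutely, and
\begin{equation}\label{price}
W-\sigma=\big(4I+o(1)\big)\frac{r^2}{u^2v^2}\qquad\text{as }u\to\infty,
\end{equation}
uniformly in $r\ge r_H(v)$. In particular, $W-\sigma=(4I+o(1))r^2v^{-4}$ on the horizon and at fixed $r$, and $W_0-\sigma=(I+o(1))u_B^{-2}$ at null infinity.
\end{thm}

\begin{thm}[\textbf{Sharpness of Price's law}]\label{thm:C}
There is a cubic form $\mathcal C\not\equiv0$ on the space of $\psi\in C^\infty([1,\infty))$ that vanish for large $r$, such that for every $\alpha\ge0$ the solution with data $1+\varepsilon\psi$ has
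\[
I=\varepsilon^3\mathcal C(\psi)+o(\varepsilon^3)\qquad\text{as }\varepsilon\to0 .
\]
\end{thm}

\begin{remark}
The starting point is the treatment of the Maxwell field by Ma \cite{Ma}. There a fixed mode is commuted with $r^2$ times the outgoing null derivative until the angular potential cancels. The limit of the resulting quantity at null infinity is the Newman--Penrose constant, and the decay rate depends on whether it vanishes. The linearization of \eqref{sys} at Schwarzschild is an $\ell=1$ equation of that paper. We show that the cancellation survives in the full system (Lemma \ref{lem:NP}). The constant is then no longer conserved: it starts at $0$ and tends to $\frac32I$. This is why the tail is $v^{-4}$ and not the linear $v^{-5}$.
\end{remark}

\begin{remark}
We do not prove that Schwarzschild is the generic final state for large data, nor a rate of convergence to the other static black holes. We also do not know whether Theorem \ref{thm:A} holds without the weak gravity condition.
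\end{remark}

\subsection{Related results}
For the self-gravitating scalar field in spherical symmetry, the large-data upper bound in Price's law is due to Dafermos--Rodnianski \cite{DR1}, and precise asymptotics were obtained by Gautam \cite{Gau}. The red-shift estimates below go back to \cite{DR1}, and the $r^2$-weighted flux is the top of the $r^p$ hierarchy of \cite{DR2}. The link between tails and the constants of Newman--Penrose \cite{NP} was made rigorous by Angelopoulos--Aretakis--Gajic \cite{AAG1,AAG2}, and was extended to spin fields in \cite{Ma,MZ}. Luk--Oh \cite{LO} showed, for a large class of equations and given a priori decay bounds, that nonlinear or time-dependent terms set the tail through the limits of higher radiation fields; see also \cite{GK}. Formula \eqref{price} is an instance of that mechanism.

Yang--Mills fields on a fixed background exist globally by Chru\'sciel--Shatah \cite{CS}. In the present ansatz on Schwarzschild, Ghanem--H\"afner \cite{GH} proved decay for small energy at non-sharp rates, and H\"afner--Huneau \cite{HH} proved that infinitely many static solutions are unstable. Bizo\'n--Chmaj--Rostworowski \cite{BCR} predicted the $t^{-4}$ tail from numerics and third-order perturbation theory. Tails of the coupled system were measured by P\"urrer--Aichelburg \cite{PA}. Static solutions were observed as end states for large data by Bizo\'n--Rostworowski--Zengino\u glu \cite{BRZ}. To our knowledge, neither the convergence for large data nor the sharp tail on a black hole had been proved, even for $\alpha=0$.

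The principle that a limit solution which does not radiate must be static is borrowed from work on soliton resolution in flat space, such as \cite{KLLS}; see \cite{Jeo} for a recent result on the Skyrme model.

\section{Conventions and basic identities}

We write $f\lesssim h$ if $f\le Ch$, and $f\sim h$ if also $h\lesssim f$. Unless stated otherwise, constants may depend on the solution but not on the point. The derivative $\pr$ is taken at fixed $v$, and $\partial$ is the $r$-derivative at fixed $u$ in $r\ge R$.

\subsection{Identities in ingoing coordinates}
Put $\gamma=\pr\lambda$. From \eqref{sys} and $[\pr,D]=\gamma\pr$ we get
\begin{gather}
\pr(r\lambda)=\frac\kappa2\Big(1-\frac{\alpha P}{r^2}\Big),\qquad \gamma=\kappa\Big(\frac m{r^2}-\frac{\alpha P}{2r^3}\Big),\label{gam}\\
DZ+\gamma Z=\frac{\kappa P'}{8r^2},\label{DZ}\\
DN=\gamma N-\frac{4\alpha X^2}{\kappa r}.\label{DN}
\end{gather}
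A localized solution has $m=1-\alpha e$, $\kappa\le1$, and
\begin{equation}\label{De}
De=-\frac{2X^2}{\kappa}-\frac{\lambda P}{2r^2}.
\end{equation}
Indeed, by \eqref{E1}--\eqref{E3} the difference $\mathcal R$ of the two sides solves $\pr\mathcal R=-2\alpha Z^2\mathcal R/r$, and it vanishes for large $r$. This also shows that \eqref{E4} follows from the other equations.

In a black hole exterior, \eqref{De} gives $0\le e\le e(0,r_H(0))$ and
\begin{equation}\label{hflux}
\int_0^\infty X(v,r_H(v))^2\,dv\le\tfrac12e(0,r_H(0)).
\end{equation}
Since $|P'|\lesssim P^{1/2}+P^{3/4}$, integration of \eqref{E1} and \eqref{E3} from infinity gives, for large $r$,
\begin{equation}\label{tails}
|\kappa-1|+|N-1|\lesssim r^{-1},\qquad |X|\lesssim r^{-1/4}.
\end{equation}

\subsection{Identities in outgoing coordinates}
For $r\ge R$ we can write $g=-b^2N\,du^2-2b\,du\,dr+r^2g_{\mathbb S^2}$, with $b=\kappa$ on $r=R$. Put $h=bN$ and $p=\partial W=X/\lambda$. The equations are those above with $(v,\kappa,Z)$ replaced by $(-u,b,p)$:
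\begin{equation}\label{out}
\partial b=\frac{2\alpha bp^2}r,\qquad \partial m=\alpha\Big(Np^2+\frac P{2r^2}\Big),\qquad
2\partial_up=\partial(hp)-\frac{bP'}{4r^2}.
\end{equation}
Also $\partial h=b(2m/r^2-\alpha P/r^3)$, and $dr/du=-h/2$ along ingoing cones. By \eqref{De}, $\int_R^\infty p^2dr\lesssim1$ on each outgoing ray, so $b=1+O(R^{-1})$. The Bondi time is given by $du_B=b(u,\infty)\,du$.

\begin{lemma}
Let $\cH=b\big(\frac12Nr^2p^2-\frac14P\big)$. Then
\begin{equation}\label{conf}
\partial_u(r^2p^2)-\partial\cH+b(r-3m)p^2=0 .
\end{equation}
\end{lemma}

\begin{proof}
Multiply the last equation of \eqref{out} by $r^2p$. This gives
\[
\partial_u(r^2p^2)=\partial\cH+\big(\tfrac12r^2\partial h-rh\big)p^2+\tfrac14P\,\partial b .
\]
The bracket equals $b(3m-r-\alpha P/2r)$, and the terms containing $\alpha$ cancel.
\end{proof}

\subsection{The linearized equation}
On Schwarzschild with $\kappa=1$ and $m=r_+/2$, the linearization of \eqref{E3} at $W=1$ is
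\begin{equation}\label{lin}
\pr D\phi=r^{-2}\phi .
\end{equation}
It has the static solution $r^2$. For solutions of \eqref{lin} we keep the notation $Z=\pr\phi$, $X=D\phi$, $p=\partial\phi$.

\section{Weak gravity condition implies a static final state}

This section proves Theorem \ref{thm:A}.

\subsection{Global bounds}

\begin{prop}\label{prop:global}
Given $K_0$ and $R_0$, there are $\delta,\varepsilon_0>0$ such that, under the weak gravity condition, the solution exists on $\{v\ge0,\ r\ge2-\delta\}$ and has a black hole exterior. Moreover $\gamma\ge\frac1{10}$ for $r\le3$, and for every $R$
\begin{equation}\label{apriori}
|\kappa-1|+|m-1|\lesssim\alpha K^2,\qquad \sup_{r\le R}\big(|1-W^2|+|Z|+|X|\big)\lesssim K,
\end{equation}
with constants depending only on $K_0,R_0,R$. Each $\pr^jW$ is bounded on $r\le R$, uniformly in $v$.
\end{prop}

\begin{proof}
Equations \eqref{E1}--\eqref{E3} determine $\kappa,m,X$ from $W$ by integration in $r$. The system thus reduces to the transport equation $DW=X$, in which $\lambda$ and $X$ are $C^{j+1}$ in $r$ when $W$ is $C^j$, $j\ge1$. The method of characteristics (compare \cite{Chr}) gives a unique smooth local solution. It continues as long as $\lambda<0$ at $r=2-\delta$ and $W$ stays bounded in $C^1$.

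Let $L=\log(1/\delta)$ and $\varepsilon_0\le\delta^4$. Until $\delta$ is fixed, constants depend only on $K_0$ and $R_0$. Assume that on $0\le v\le T$
\begin{equation}\label{boot}
|Z|\le K/\delta\ \text{ for }r\le3,\qquad \lambda<0\ \text{ at }r=2-\delta .
\end{equation}
For small $\delta$ this holds at $v=0$, where also $e\lesssim K^2$.

We have $m\le1$ as long as $N\ge0$ on $[r,\infty)$. Hence $N\ge1-2/r$ for $r>2$. By \eqref{DN}, an outgoing ray traced backwards from a point with $N>0$ stays in $\{N>0\}$, so it reaches $v=0$. Now \eqref{De} gives
\begin{equation}\label{en}
\int_2^\infty\Big(\Big(1-\frac2r\Big)Z^2+\frac P{r^2}\Big)dr\lesssim K^2 .
\end{equation}
Thus $|1-W^2|\lesssim K$ at some point of $[3,4]$, and the oscillation of $W$ on $[2+\delta,4]$ is $O(KL^{1/2})$. By \eqref{boot} the same holds on $[2-\delta,4]$. On this interval, therefore, $|1-W^2|\lesssim KL$ and $|P'|\lesssim KL^{3/2}$.

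Equations \eqref{E1} and \eqref{E2} now give $|\kappa-1|+|m-1|+\alpha P\lesssim\alpha K^2\delta^{-2}\le\delta^2$ for $r\le3$. For small $\delta$ it follows that $\lambda\le-\delta/8$ at $r=2-\delta$, and that $\gamma\ge\frac1{10}$ for $r\le3$. Backward rays remain in $[2-\delta,3]$, so \eqref{DZ} yields $|Z|\lesssim KL^{3/2}$ there. This improves \eqref{boot} if $\delta$ is small, and we fix such a $\delta$.

On $[3,R]$, \eqref{en} gives $|1-W^2|\lesssim K$. Rays cross this interval in bounded time, so \eqref{DZ} gives $|Z|\lesssim K$. The bound on $X$ follows from \eqref{E3} and \eqref{en}. Commuting \eqref{DZ} with $\pr^j$ replaces $\gamma$ by $(j+1)\gamma$ and adds terms that are bounded by induction. This proves global existence and the stated bounds.

Finally, $\lambda<0$ at $r=2-\delta$, $\lambda>0$ at $r=3$, and $\pr\lambda\ge\frac1{10}$ in between. So exactly one outgoing ray $r=r_H(v)$ stays in $[2-\delta,3]$ for all $v\geq0$, and all rays outside it escape to infinity. On this ray $N\ge0$, since otherwise \eqref{DN} would force $N\to-\infty$. Hence $N>0$ for $r>r_H(v)$.
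\end{proof}

\subsection{Solutions with no flux through the horizon}

\begin{lemma}\label{lem:rigid}
\begin{enumerate}
\item[(i)] Consider a solution of \eqref{sys} on $\mathbb R\times[r_+,\infty)$ that obeys the bounds of Proposition \ref{prop:global}, with $\kappa\to1$ as $r\to\infty$. If $\lambda=0$ and $W\equiv a$ on $r=r_+$, then the solution is static, and it is determined by $(r_+,a)$.
\item[(ii)] Let $\phi$ solve \eqref{lin} on $\mathbb R\times[r_+,\infty)$, with $Z$ bounded on bounded $r$-intervals. If $\phi\equiv a$ on $r=r_+$, then $\phi=ar^2/r_+^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take two solutions as in (i) with the same $(r_+,a)$. Reparametrize $v$ in each so that $\kappa=1$ on $r=r_+$. Let $d(r)$ be the supremum of $|Z-\tilde Z|$ over $\mathbb R\times[r_+,r]$, and work on a bounded $r$-interval. By \eqref{E1}, \eqref{E2} and \eqref{gam}, the differences of $W,\kappa,m,\lambda,\gamma$ are $O(\int_{r_+}^rd)$. Since $\pr\tilde Z$ is bounded, \eqref{DZ} gives
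\[
(D+\gamma)(Z-\tilde Z)=O\Big(\int_{r_+}^rd\Big).
\]
The backward ray from $(v,r)$ stays in $[r_+,r]$. It spends a bounded time in $r\ge3$, and $\gamma\gtrsim1$ on the rest of it. Integration along this ray gives $d(r)\lesssim\int_{r_+}^rd$, so $d=0$.

Applied to a solution and its time translates, this shows that the solution is static in the new parametrization. The normalization of $\kappa$ at infinity shows that the reparametrization is affine. This proves (i). For (ii), apply the same estimate to $\phi-ar^2/r_+^2$.
\end{proof}

\subsection{Static black holes}
For a static black hole we normalize $\kappa(\infty)=1$. We may take $b=\kappa$ and $p=Z$, and \eqref{conf} becomes
\begin{equation}\label{Hmon}
\pr\cH=\kappa(r-3m)Z^2,\qquad \cH=\kappa\big(\tfrac12Nr^2Z^2-\tfrac14P\big).
\end{equation}

\begin{lemma}\label{lem:static}
Consider static black holes with a fixed $r_+\in[1,2]$.
\begin{enumerate}
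\item[(i)] We have $|W|\le1$. If $m\le r/3$ on $[8,\infty)$, then $\cH\le0$ there, and either $W\equiv0$ or $W\to\pm1$ as $r\to\infty$.
\item[(ii)] There is an absolute constant $c_0>0$ with the following property. If $m\le r/3$ on $[8,\infty)$, and $|1-W^2|+\alpha(P+Z^2)\le c_0$ on $[r_+,8]$, then $W\equiv\pm1$.
\item[(iii)] If $\alpha\le\frac18$, the set $\cA$ of horizon values $a=W(r_+)$ contains no nontrivial interval.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The function $X=\lambda Z$ vanishes at $r_+$. It has a limit at infinity, which is $0$ because the energy is finite. Suppose $W>1$ at some point. If $Z\ge0$ there, then \eqref{E3} makes $X$ positive and increasing further out. If $Z<0$ there, then $X$ stays below a negative constant further in. Both are impossible, and $W<-1$ is excluded in the same way.

It follows that $|X|\lesssim r^{-1}$. So $\cH$ is bounded, and \eqref{Hmon} gives $\int^\infty rZ^2dr<\infty$. In the variable $\tau=\log r$,
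\begin{equation}\label{tau}
NW_{\tau\tau}=\big(2N-1+\alpha Pr^{-2}\big)W_\tau+\tfrac14P' .
\end{equation}
Thus $W_\tau$ is square integrable and Lipschitz, so it tends to $0$. Then $P$, and hence $W$, has a limit. By \eqref{tau} the limit of $W$ is $0$ or $\pm1$, and correspondingly $\cH\to-\frac14$ or $\cH\to0$. As $\cH$ is nondecreasing on $[8,\infty)$, it is nonpositive there. Since $\cH\ge-\frac14$, the first case forces $W\equiv0$.

(ii) We may assume that $\phi=W-1$ is $O(c_0)$. On $[r_+,8]$, \eqref{E1}, \eqref{E3} and \eqref{gam} give
\[
\Big(1-\frac{r_+}r\Big)\pr\phi=\big(2+O(c_0)\big)\int_{r_+}^r\big(1+O(c_0)\big)\frac{\phi}{\rho^2}\,d\rho .
\]
This Volterra equation implies $\phi=\phi(r_+)r_+^{-2}(r^2+O(c_0))$, and the same for the first derivative. Therefore $\cH(8)=\kappa\phi(8)^2(2N(8)-1+O(c_0))$, where $N(8)\ge\frac34-O(c_0)$. Since $\cH(8)\le0$, we get $\phi(r_+)=0$.

(iii) By \eqref{E3} and \eqref{gam},
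\[
Z=r\int_{r_+}^r\frac{\kappa P'}{4\rho^2}\,d\rho\Big/\int_{r_+}^r\kappa\Big(1-\frac{\alpha P}{\rho^2}\Big)d\rho .
\]
Here $|P'|\le2$, $\kappa$ is nondecreasing and $\rho^{-2}$ is decreasing, so Chebyshev's integral inequality gives $|Z|\le1$. Then $\pr m\le\frac32\alpha$, so $m\le r/3$ on $[8,\infty)$, and (i) gives $|rZ|\lesssim1$. These bounds are uniform in $a\in\cA$, hence $\cA$ is closed. By (ii), the points $\pm1$ are isolated in $\cA$.

We use two standard facts about the static equations; see \cite{BFM}. First, the solution that is regular at $r_+$ depends analytically on $a$. Second, $(W,rZ,m,1/r)$ solves an analytic autonomous system in $\tau$, with lines of equilibria $(\pm1,0,m,0)$ whose transversal eigenvalues are $2,-1,-1$. The orbits that stay near such an equilibrium for all large $\tau$ converge exponentially, and they form an analytic hypersurface $\Sigma$.

Suppose $\cA$ contains an interval. By the symmetry $W\mapsto-W$, some component of $\cA$ with nonempty interior has a right endpoint $a_1\in(0,1)$. By (i), the corresponding solution tends to $\pm1$. Given $0<\eta\ll\eta_1^2\ll1$, choose $R'$ so large that, for all $a\in\cA$ near $a_1$, we have $|W(R')\mp1|<\eta_1$ and $\cH(R')\ge-\eta$. For these $a$ we have $-\eta\le\cH\le0$ on $[R',\infty)$, and $\int_{R'}^\infty rZ^2dr\lesssim\eta$. If $|W\mp1|$ moved from $\eta_1$ to $2\eta_1$, we would have $|rZ|\gtrsim\eta_1$ on the way, and so $\int rZ^2dr\gtrsim\eta_1^2$. This is impossible. Hence the orbit stays near the equilibrium and lies on $\Sigma$.

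Conversely, orbits on $\Sigma$ have finite energy. So near $a_1$ the set $\cA$ is the zero set of an analytic function. This function vanishes to the left of $a_1$, hence on both sides, which contradicts the choice of $a_1$.
\end{proof}

\subsection{Closing the proof of Theorem \ref{thm:A}}
Let $v_j\to\infty$ and consider the translates of the solution by $v_j$. By Proposition \ref{prop:global} and the equations, $m$ and all $\pr^iW$ are uniformly Lipschitz on bounded $r$-intervals. The functions $\log\kappa$ and $X$ are integrals over $[r,\infty)$ whose tails are uniformly small, by \eqref{tails}. So a subsequence converges locally uniformly to a solution on $\mathbb R\times[r_+,\infty)$. The limit has finite energy, $m\le1$, and $\kappa\to1$ at infinity.

In the limit, $r=r_+$ is an outgoing ray, so $\lambda=0$ on it and $r_+\le2$. By \eqref{hflux}, also $X=0$ on it. Thus $W$ is a constant $a$ on $r=r_+$, and by Lemma \ref{lem:rigid} the limit is the static black hole determined by $(r_+,a)$.

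The possible values of $a$ are the limit points of $W(v,r_H(v))$, and they form an interval. Decrease $\varepsilon_0$ and choose $K_1$ so that \eqref{apriori} implies the hypothesis of Lemma \ref{lem:static}(ii) whenever $K\le K_1$. Decrease $\varepsilon_0$ further so that $8\varepsilon_0\le K_1^2$. If $K\le K_1$, then $a=\pm1$. Otherwise $\alpha\le\frac18$, and Lemma \ref{lem:static}(iii) applies. In both cases the interval is a point, so the solution converges. If $a=\pm1$, the settling condition follows, because $W$ and $Z$ are uniformly Lipschitz on $[r_H(v),r_+]$. \qed

\section{Settling condition implies uniform convergence}\label{sec:unif}

From now on $\alpha\ge0$ is arbitrary and the settling condition holds. Replacing $W$ by $\sigma W$, we assume $\sigma=1$, and we put $\phi=W-1$.

By \eqref{E1}, \eqref{E3} and \eqref{tails}, $\kappa\to1$ and $X\to0$ uniformly as $v\to\infty$. The mass is monotone and bounded on the horizon, so by \eqref{E2} it tends to a constant on bounded $r$-intervals. This constant is $r_+/2$, because $dr_H/dv=\lambda$ is integrable.

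The nonlinearity in \eqref{E3} has the same $r^{-2}$ weight as the linear term, so local convergence is not enough to treat it as a perturbation. The next result supplies smallness up to null infinity.

\begin{prop}\label{prop:unif}
For large $R$ we have $\sup_u\int_R^\infty r^2p^2\,dr<\infty$. Consequently $W$ is bounded, $|p|\lesssim r^{-1}$, and $\sup_{r\ge R}|\phi(u,r)|\to0$ as $u\to\infty$.
\end{prop}

\begin{proof}
Take $R\ge8$. Integrate \eqref{conf} over $\{0\le u\le u_2,\ r\ge R,\ v\le V\}$. The bulk term is nonnegative, the flux through $u=0$ vanishes, and the flux through $v=V$ is $\int\frac14bP\,du\ge0$. Letting $V\to\infty$,
\begin{equation}\label{flux2}
\int_R^\infty r^2p^2(u_2,r)\,dr\le-\int_0^{u_2}\cH(v,R)\,dv .
\end{equation}
We bound the right side using the flux through the horizon.

Let $a(v)=\phi(v,r_H(v))$. Then $a'=X(v,r_H(v))$ is square integrable, by \eqref{hflux}. Put
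\[
\tilde\phi=\phi-ar^2/r_+^2,\qquad \tilde Z=\pr\tilde\phi .
\]
Given $\eta>0$, choose $v_1$ so that for $v\ge v_1$ and $r_H(v)\le r\le R$ the quantities $\phi,\kappa,\lambda,\gamma,r_H$ are within $\eta$ of their limits. In this region $\kappa P'/8=(1+O(\eta))\phi$ and $2(\lambda+r\gamma)=1+O(\eta)$. So \eqref{DZ} gives
\[
(D+\gamma)\tilde Z=S,\qquad |S|\lesssim|\tilde\phi|+|a'|+\eta|a| .
\]
Here and below, constants depend on $R$ but not on $\eta$. For $\Lambda>0$,
\[
\partial_v\big(e^{-\Lambda r}\tilde Z^2\big)+\pr\big(\lambda e^{-\Lambda r}\tilde Z^2\big)+(\gamma+\Lambda\lambda)e^{-\Lambda r}\tilde Z^2=2e^{-\Lambda r}\tilde ZS .
\]
Integrate this over $v_1\le v\le v_2$, $r_H\le r\le R$. There is no flux through the horizon, the flux through $r=R$ has the good sign, and $\gamma+\Lambda\lambda\ge\gamma\gtrsim1$. Since $\tilde\phi=O(\eta a)$ on the horizon, integration by parts gives
\[
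\int_{r_H}^Re^{-\Lambda r}\tilde\phi^2dr\le\frac4{\Lambda^2}\int_{r_H}^Re^{-\Lambda r}\tilde Z^2dr+C\eta^2a^2 .
\]
Fix $\Lambda$ large enough to absorb the $\tilde\phi$ term. With $y(v)^2=\int_{r_H}^R\tilde Z^2dr$, we obtain
\begin{equation}\label{obs}
\int_{v_1}^{v_2}y^2dv\lesssim y(v_1)^2+\int_{v_1}^{v_2}\big(a'^2+\eta^2a^2\big)dv .
\end{equation}

Now integrate $\pr\tilde\phi=\tilde Z$ and \eqref{E3} from the horizon to $r=R$. Up to errors $O(y+|a'|+\eta|a|)$, this gives $\phi=aR^2/r_+^2$ and $X=a(R-r_+)/r_+^2$, and hence $p=2aR/r_+^2$. Because $2N-1\ge\frac12$ at $r=R$, there is $c>0$ such that
\[
\cH(v,R)\ge ca^2-C\big(y^2+a'^2+\eta^2a^2\big).
\]
For small $\eta$, this and \eqref{obs} bound the right side of \eqref{flux2} independently of $u_2$.

By Cauchy--Schwarz, $|\phi(u,r)-\phi(u,R')|\lesssim R'^{-1/2}$ for $r\ge R'\ge R$. So $W$ is bounded and the convergence is uniform. Finally, \eqref{E3} gives $|X|\lesssim r^{-1}$.
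\end{proof}

\section{Price's law}

In this section we prove Theorems \ref{thm:B} and \ref{thm:C}.

\subsection{The Newman--Penrose quantity}
For $r\ge R$ define
\[
\Psi=r^2\partial W,\qquad \Theta=r^{-2}\partial\Psi .
\]
For the linear equation \eqref{lin}, $\lim_{r\to\infty}r^4\Theta$ is the $\ell=1$ Newman--Penrose constant of \cite{Ma}.

\begin{lemma}\label{lem:NP}
A localized solution satisfies, on each ingoing cone,
\begin{equation}\label{NP}
\kappa^2N^2\Theta(v,r)=-\int_r^\infty\kappa^2Np\,\Big(\frac{3(W^2-1)}{\rho^2}+\cQ\Big)d\rho,
\end{equation}
where
\[
\cQ=\frac{12m}{r^3}-\alpha\Big(\frac{6P}{r^4}-\frac{3P'p}{2r^3}+\frac{2p^2}{r^2}\Big(1-\frac{\alpha P}{r^2}\Big)\Big).
\]
\end{lemma}

\begin{proof}
Let $Y=2\partial_u-h\partial$, which equals $-h\pr$. By \eqref{out},
\begin{equation}\label{YPsi}
Y\Psi=\Big(\partial h-\frac{2h}r\Big)\Psi-\frac{bP'}4,\qquad
\partial h-\frac{2h}r=b\Big(-\frac2r+\frac{6m}{r^2}-\frac{\alpha P}{r^3}\Big).
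\end{equation}
Differentiating, and using $[Y,\partial]=(\partial h)\partial$, we find
\[
Y\Theta=2(\partial h)\Theta+p\,\partial\Big(\partial h-\frac{2h}r\Big)-\frac{\partial(bP')}{4r^2}.
\]
By \eqref{out} again,
\begin{align*}
\partial\Big(\partial h-\frac{2h}r\Big)&=b\Big(\frac2{r^2}-\frac{12m}{r^3}+\frac{6\alpha P}{r^4}-\frac{\alpha P'p}{r^3}+\frac{2\alpha p^2}{r^2}\Big(1-\frac{\alpha P}{r^2}\Big)\Big),\\
\tfrac14\partial(bP')&=bp\Big(2+3(W^2-1)+\frac{\alpha P'p}{2r}\Big).
\end{align*}
The two terms $2bp/r^2$ cancel, leaving $Y\Theta=2(\partial h)\Theta-bp\big(3(W^2-1)r^{-2}+\cQ\big)$. Since $\partial h/h=\gamma/\lambda$, the integrating factor is $\lambda^2$. Finally, $\Theta=0$ for large $r$ on each ingoing cone.
\end{proof}

By Proposition \ref{prop:unif}, $|\cQ|\lesssim r^{-3}$. Also $\cQ\to6r_+r^{-3}$ locally uniformly as $v\to\infty$.

\subsection{Ancient solutions of the linearized equation}

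\begin{lemma}\label{lem:liou}
Let $\phi\in C^1$ solve \eqref{lin} on $\{v\le0,\ r\ge r_+\}$, with $\phi,Z,X$ bounded for $r\le R$. Suppose that for $r\ge R$ the function $\Theta=r^{-2}\partial(r^2p)$ is bounded and
\begin{equation}\label{NPlin}
N^2\Theta=-\int_r^\infty\frac{6r_+Np}{\rho^3}\,d\rho .
\end{equation}
Then $\phi=0$.
\end{lemma}

\begin{proof}
Integrating $\partial(r^2p)=r^2\Theta$ from $r=R$ gives $|p|\lesssim r$, and then \eqref{NPlin} gives $|\Theta|\lesssim r^{-1}$. Two more rounds give $|\Theta|\lesssim r^{-3}$, and so $|p|\lesssim r^{-2}\log r$. In particular $\phi$ is bounded. For $s\le0$ let
\[
\mathcal E(s)=\int_{\{v=s,\ r\le R\}}\Big(NZ^2+\frac{2\phi^2}{r^2}\Big)dr+\int_{\{u=s,\ r\ge R,\ v\le0\}}\Big(Np^2+\frac{2\phi^2}{r^2}\Big)dr .
\]
This function is bounded. By the energy identity it is nonincreasing, and its decrease controls the flux through the horizon. Hence $X(\cdot,r_+)\in L^2(-\infty,0)$.

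The bounds on $\phi,Z,X,\Theta$ make $\phi$ and $X$ uniformly Lipschitz on bounded $r$-intervals. Take any limit of the translates $\phi(\cdot+s_j,\cdot)$ with $s_j\to-\infty$. It has $X=0$ on the horizon, so it is a multiple of $r^2$ by Lemma \ref{lem:rigid}(ii). It is also bounded, so it vanishes. Thus $\phi,X\to0$ locally uniformly as $v\to-\infty$. Integrating $(D+\gamma)Z=r^{-2}\phi$ along backward rays shows that $Z\to0$ as well. By dominated convergence $\mathcal E(-\infty)=0$. Hence $\mathcal E\equiv0$ and $\phi=0$.
\end{proof}

\subsection{Weighted estimates}
Translate $v$ so that the initial cone is $v=R$. Then $p=\Theta=0$ outside the ray $u=R$. In the region $\{u\ge R,\ r\ge R\}$ we have
\begin{equation}\label{geom}
v\sim u+r,\qquad \kappa\sim N\sim b\sim1,\qquad |dr/du|\sim1\ \text{ along ingoing cones},
\end{equation}
with constants independent of large $R$. We call $\{u\le v/2\}$ the \emph{wave zone}; there $r\sim v$. For $(k,\nu)=(\frac72,\frac14)$ or $(4,0)$, let $w=r^{-\nu}v^{-k}$ and
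\[
\fM(V)=\sup_{v\le V,\ r\le R}v^k\big(|\phi|+|X|\big),\qquad \fN(V)=\sup_{v\le V,\ r\ge R}|\Theta|/w .
\]
Both are finite for each $V$.

\begin{prop}\label{prop:weight}
If $R$ is large, then $\fM$ and $\fN$ are bounded, for both choices of $(k,\nu)$.
\end{prop}

\begin{proof}
We carry out Steps 1--3 first for $(\frac72,\frac14)$, and then for $(4,0)$.

\emph{Step 1: outgoing rays.} Integrate $\partial(r^2p)=r^2\Theta$ and $\partial\phi=p$ from $r=R$. By \eqref{geom} and $k+\nu>3$,
\begin{equation}\label{pphi}
r^2|p|\lesssim(\fM+\fN)\Big(\frac rv\Big)^{3-\nu}u^{3-k-\nu},\qquad
|\phi|\lesssim(\fM+\fN)\Big(\frac rv\Big)^{2-\nu}u^{2-k-\nu},
\end{equation}
where $\fM,\fN$ are evaluated at $v$. The constants do not depend on $R$; for the boundary terms we use $ru/v\gtrsim R$. Outside the wave zone, \eqref{pphi} reads $|p|\lesssim(\fM+\fN)r^{1-\nu}v^{-k}$. Inside it, it reads $|p|\lesssim(\fM+\fN)v^{-2}u^{3-k-\nu}$.

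\emph{Step 2: ingoing cones.} Write the right side of \eqref{NP} as $J+J_\cQ$, where $J$ is the term containing $W^2-1$. Split the integrals at $u=v/2$, and use $u$ as the variable in the wave zone. Step 1 gives
\begin{equation}\label{JQ}
|J_\cQ|\lesssim\int_r^\infty\frac{|p|}{\rho^3}d\rho\lesssim(\fM+\fN)\,w\Big(\frac1r+\frac{\log v}v\Big)\lesssim(\fM+\fN)\,w\,r^{-1/2}.
\end{equation}

Consider $J$ for $(k,\nu)=(\frac72,\frac14)$. Given $\eta>0$, Proposition \ref{prop:unif} provides $u_1$ such that $|W^2-1|\le\eta$ for $u\ge u_1$. The part of $J$ with $u\ge u_1$ is at most a constant times
\[
\eta(\fM+\fN)\Big(v^{-7/2}\int_r^\infty\rho^{-5/4}d\rho+v^{-4}\int_0^vu^{-3/4}du\Big)\lesssim\eta(\fM+\fN)\,w .
\]
Since $W$ is bounded and is constant outside $u=R$, \eqref{E3} gives $|p|\lesssim u\,r^{-2}$. So the part with $u\le u_1$ is $O_{u_1}(v^{-4})$. Altogether,
\begin{equation}\label{J1}
|J|\le\big(C_\eta+C\eta(\fM+\fN)\big)w .
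\end{equation}

When $(k,\nu)=(4,0)$, the first case is already proved. Then \eqref{pphi} for $(\frac72,\frac14)$ gives
\begin{equation}\label{J2}
r^{-2}|(W^2-1)p|\lesssim r^{1/2}v^{-9/2}u^{-5/2}.
\end{equation}
This contributes $O(v^{-11/2})$ outside the wave zone and $O(v^{-4})$ inside it. So \eqref{J1} holds in this case too.

Choosing $R$ large and $\eta$ small, we conclude that $\fN\lesssim1+\fM$. From now on $R$ is fixed.

\emph{Step 3: the region $r\le R$.} For late times $\gamma\gtrsim1$ on $r\le R$. So \eqref{DZ} gives
\begin{equation}\label{Zb}
|Z|\lesssim(1+\fM)v^{-k}\qquad\text{for }r\le R .
\end{equation}
Suppose that $\fM$ is unbounded. Then there are points $(v_j,r_j)$, with $v_j\to\infty$ and $r_j\le R$, at which $v_j^k(|\phi|+|X|)=\fM(v_j)\to\infty$. For $v\le0$ set
\[
\phi_j(v,r)=v_j^k\,\phi(v+v_j,r)/\fM(v_j),
\]
and rescale $Z,X,p,\Theta$ in the same way. By Steps 1 and 2, \eqref{Zb} and \eqref{DZ}, all these functions are locally bounded, uniformly in $j$. Thus $\phi_j$ is equicontinuous. So is $X_j$: the derivative $\pr X_j$ is bounded by \eqref{E3}, and $\partial p_j$ is bounded for $r\ge R$.

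Pass to a subsequence along which $\phi_j$ and $X_j$ converge locally uniformly. Integrating \eqref{DZ} along backward rays shows that $Z_j$ converges too. The translated metrics tend to Schwarzschild and $P'/(8\phi)\to1$. So the limit $\phi_\infty$ solves \eqref{lin}, and $\phi_\infty,Z_\infty,X_\infty$ are bounded for $r\le R$.

We now pass to the limit in \eqref{NP}. The rescaled $J$ tends to zero, because $\eta$ in \eqref{J1} is arbitrary and $\fM(v_j)\to\infty$. By \eqref{JQ}, the range $\rho\ge R'$ contributes $O(R'^{-1/2})$ to the rescaled $J_\cQ$. Hence $\Theta_j$ converges locally uniformly to a bounded function that satisfies \eqref{NPlin}. Lemma \ref{lem:liou} gives $\phi_\infty=0$. This contradicts $(|\phi_j|+|X_j|)(0,r_j)=1$.
\end{proof}

\subsection{Closing the proof of Theorem \ref{thm:B}}
By Proposition \ref{prop:weight}, $\partial\Psi=r^2\Theta$ is integrable along outgoing rays. So the radiation fields exist, with $\Psi\to-W_1$. By \eqref{pphi} for $(k,\nu)=(\frac72,\frac14)$,
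\begin{equation}\label{rad}
|W_0-1|\lesssim u^{-7/4},\qquad |W_1|\lesssim u^{-3/4},
\end{equation}
so $I$ converges absolutely.

We first find the limit of $v^4J$. By \eqref{J2}, only the wave zone contributes. There
\[
v^4J=-\int3\kappa^2N\,(W^2-1)\,\Psi\,\Big(\frac v\rho\Big)^4\,\frac{bN}2\,du',
\]
where $u'$ runs from $R$ to $\min(u,v/2)$, and the integrand is $O(u'^{-5/2})$. For fixed $u'$ and $v\to\infty$ we have $\rho/v\to\frac12$ and $\kappa,N\to1$. Dominated convergence gives
\begin{equation}\label{Jlim}
v^4J\to24I\qquad\text{as }u\to\infty,\text{ uniformly in }r\ge R .
\end{equation}
For fixed $u$, the same argument and \eqref{JQ} give $\lim_{r\to\infty}r^4\Theta=\frac32\int^u(W_0^2-1)W_1\,du_B$. This is the evolution of the Newman--Penrose constant described in the introduction.

Next let $v_j\to\infty$ and consider $v_j^4\phi(v+v_j,r)$. As in Step 3, a subsequence converges to a solution $\phi_\infty$ of \eqref{lin} with bounded $\Theta$. By \eqref{Jlim}, it satisfies
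\[
N^2\Theta=24I-\int_r^\infty\frac{6r_+Np}{\rho^3}\,d\rho .
\]
The static solution $4Ir^2$ has $p=8Ir$ and $\Theta=24I$, and it satisfies the same identity. By Lemma \ref{lem:liou}, $\phi_\infty=4Ir^2$. Therefore $v^4\phi\to4Ir^2$ on bounded $r$-intervals, which proves \eqref{price} for $r\le R$. Likewise $v^4p\to8Ir$ and $v^4\Theta\to24I$ on bounded intervals of $[R,\infty)$. By \eqref{JQ}, \eqref{Jlim} and \eqref{tails}, the last limit is uniform in $r\ge R$ as $u\to\infty$.

For $r\ge R$, integration along outgoing rays gives
\[
\phi(u,r)=\phi(u,R)+R^2p(u,R)\Big(\frac1R-\frac1r\Big)+\int_R^r\rho\Big(1-\frac\rho r\Big)\Theta(u,\rho)\,d\rho .
\]
We have $dv/dr=2/(\kappa N)$ on these rays, so $v=(1+o(1))(u+2r)$ as $u\to\infty$. Inserting the limits just found,
\[
\phi=\big(24I+o(1)\big)\int_0^r\frac{\rho(1-\rho/r)}{(u+2\rho)^4}\,d\rho=\big(4I+o(1)\big)\frac{r^2}{u^2(u+2r)^2}.
\]
This is \eqref{price}. Finally, $b(u,\infty)\to1$ by \eqref{out}, so $u_B/u\to1$, and the statement at null infinity follows. Both sides of \eqref{price} are odd under $W\mapsto-W$, which covers the case $\sigma=-1$. \qed

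\subsection{Closing the proof of Theorem \ref{thm:C}}
Fix $\alpha$ and $\psi$, and let $\varepsilon>0$ be small. By Theorem \ref{thm:A} and \eqref{apriori}, the settling condition holds with $\sigma=1$.

\emph{Uniform bounds.} By \eqref{apriori}, the proof of Proposition \ref{prop:unif} applies from the initial cone on, with $\eta=O(\varepsilon)$. It gives $|\phi|+r|p|\lesssim\varepsilon$ everywhere. In Proposition \ref{prop:weight} for $(k,\nu)=(\frac72,\frac14)$, we may then choose $R$ independent of $\varepsilon$ and take $u_1=R$. Step 2 gives $\fN\lesssim\fM$, and \eqref{Zb} holds with $\varepsilon$ in place of $1$.

Suppose that $\sup_V\fM/\varepsilon$ were unbounded along a sequence $\varepsilon_j\to0$. The corresponding times $v_j$ would tend to infinity, by \eqref{apriori}. The metrics converge uniformly to Schwarzschild of mass $1$, so Step 3 applies to this sequence of solutions and gives a contradiction. Hence $\fM+\fN\lesssim\varepsilon$, and \eqref{rad} holds with a factor $\varepsilon$.

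\emph{The cubic term.} Letting $r\to\infty$ in \eqref{YPsi} gives $2\,dW_1/du_B=W_0(W_0^2-1)$. Since $W_1$ vanishes initially and tends to $0$, we have $\int W_0(W_0^2-1)W_1\,du_B=0$. Subtracting this from $I$,
\[
I=-\int(W_0-1)^2(W_0+1)\,W_1\,du_B .
\]
As $\varepsilon\to0$, $\phi/\varepsilon$ converges locally uniformly to the localized solution of \eqref{lin} with data $\psi$, and $p/\varepsilon$ converges too. By the uniform bounds, the radiation fields also converge: $W_1/\varepsilon\to f$ and $(W_0-1)/\varepsilon\to f'$. Here $f\in H^1(\mathbb R)$ depends linearly on $\psi$ and is supported in a half-line. Dominated convergence gives
\[
I=\varepsilon^3\mathcal C(\psi)+o(\varepsilon^3),\qquad \mathcal C(\psi)=-2\int ff'^2\,du .
\]

\emph{Nonvanishing.} Use the Schwarzschild retarded time as the variable $u$. The functions $f$ form a vector space. This space is invariant under $f\mapsto f(\cdot+s)$ for $s\ge0$, because a linear solution can be restarted on any later ingoing cone. Suppose that $\mathcal C\equiv0$. Polarizing with two translates of $f$ gives
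\[
\int f(u+s)\,G(u)\,du=0\quad\text{for all }s\in\mathbb R,\qquad G=f'^2-(f^2)''.
\]
The Fourier transform of $G$ is continuous, and $\hat G(0)=\int f'^2$. If $f\ne0$, then $\hat f$ must vanish near $0$. This is impossible for a nonzero $L^2$ function supported in a half-line. So $f=0$ for every $\psi$.

On the other hand, \eqref{lin} implies $\partial(\lambda Z)=\phi/r^2$ along outgoing rays. On the ray through the point $r=4$ of the initial cone, this gives
\[
-f''=\lim_{r\to\infty}\lambda Z=\tfrac14\psi'(4)+\int_4^\infty\frac\phi{\rho^2}\,d\rho .
\]
By the energy identity, the integral is $O(\|\psi\|_{H^1})$. Choosing $\psi$ with $|\psi'(4)|\gg\|\psi\|_{H^1}$ gives $f\ne0$. This contradiction shows that $\mathcal C\not\equiv0$. \qed

\begin{thebibliography}{99}
\bibitem{AAG1} Y.~Angelopoulos, S.~Aretakis and D.~Gajic, \emph{A vector field approach to almost-sharp decay for the wave equation on spherically symmetric, stationary spacetimes}, Ann. PDE \textbf{4} (2018).
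\bibitem{AAG2} Y.~Angelopoulos, S.~Aretakis and D.~Gajic, \emph{Late-time asymptotics for the wave equation on spherically symmetric, stationary spacetimes}, Adv. Math. \textbf{323} (2018).
\bibitem{Biz} P.~Bizo\'n, \emph{Colored black holes}, Phys. Rev. Lett. \textbf{64} (1990).
\bibitem{BCR} P.~Bizo\'n, T.~Chmaj and A.~Rostworowski, \emph{Late-time tails of a Yang--Mills field on Minkowski and Schwarzschild backgrounds}, arXiv:0704.0993.
\bibitem{BRZ} P.~Bizo\'n, A.~Rostworowski and A.~Zengino\u glu, \emph{Saddle-point dynamics of a Yang--Mills field on the exterior Schwarzschild spacetime}, Class. Quantum Grav. \textbf{27} (2010).
\bibitem{BFM} P.~Breitenlohner, P.~Forg\'acs and D.~Maison, \emph{Static spherically symmetric solutions of the Einstein--Yang--Mills equations}, Comm. Math. Phys. \textbf{163} (1994).
\bibitem{Chr} D.~Christodoulou, \emph{The problem of a self-gravitating scalar field}, Comm. Math. Phys. \textbf{105} (1986).
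\bibitem{CS} P.~T.~Chru\'sciel and J.~Shatah, \emph{Global existence of solutions of the Yang--Mills equations on globally hyperbolic four dimensional Lorentzian manifolds}, Asian J. Math. \textbf{1} (1997).
\bibitem{DR1} M.~Dafermos and I.~Rodnianski, \emph{A proof of Price's law for the collapse of a self-gravitating scalar field}, Invent. Math. \textbf{162} (2005).
\bibitem{DR2} M.~Dafermos and I.~Rodnianski, \emph{A new physical-space approach to decay for the wave equation with applications to black hole spacetimes}, XVIth International Congress on Mathematical Physics, 2010.
\bibitem{GK} D.~Gajic and L.~Kehrberger, \emph{Linear and nonlinear late-time tails on dynamical black hole spacetimes via time integrals}, preprint.
\bibitem{Gau} O.~Gautam, \emph{Late-time tails and mass inflation for the spherically symmetric Einstein--Maxwell--scalar field system}, preprint, 2024.
\bibitem{GH} S.~Ghanem and D.~H\"afner, \emph{The decay of the $SU(2)$ Yang--Mills fields on the Schwarzschild black hole for spherically symmetric small energy initial data}, J. Geom. Phys. \textbf{123} (2018).
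\bibitem{HH} D.~H\"afner and C.~Huneau, \emph{Instability of infinitely many stationary solutions of the $SU(2)$ Yang--Mills fields on the exterior of the Schwarzschild black hole}, Adv. Differential Equations \textbf{24} (2019).
\bibitem{Jeo} U.~Jeong, \emph{Stable soliton resolution for the corotational Skyrme model}, arXiv:2611.05352.
\bibitem{KLLS} C.~Kenig, A.~Lawrie, B.~Liu and W.~Schlag, \emph{Stable soliton resolution for exterior wave maps in all equivariance classes}, arXiv:1409.3644.
\bibitem{LO} J.~Luk and S.-J.~Oh, \emph{Late time tail of waves on dynamic asymptotically flat spacetimes of odd space dimensions}, arXiv:2404.02220.
\bibitem{Ma} S.~Ma, \emph{Almost Price's law in Schwarzschild and decay estimates in Kerr for Maxwell field}, J. Differential Equations \textbf{339} (2022).
\bibitem{MZ} S.~Ma and L.~Zhang, \emph{Price's law for spin fields on a Schwarzschild background}, Ann. PDE \textbf{8} (2022).
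\bibitem{NP} E.~T.~Newman and R.~Penrose, \emph{New conservation laws for zero rest-mass fields in asymptotically flat space-time}, Proc. Roy. Soc. A \textbf{305} (1968).
\bibitem{PA} M.~P\"urrer and P.~C.~Aichelburg, \emph{Tails for the Einstein--Yang--Mills system}, arXiv:0810.2648.
\bibitem{SWY} J.~Smoller, A.~Wasserman and S.-T.~Yau, \emph{Existence of black hole solutions for the Einstein--Yang/Mills equations}, Comm. Math. Phys. \textbf{154} (1993).
\end{thebibliography}

\end{document}
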